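\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bp}{\mathbf p}
\title{Gaussian Components and Edge Statistics of Matrix Models
\footnote{keywords and phrases: random matrices, multi-matrix models,
Tracy--Widom distribution, Janossy densities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

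\begin{abstract}
We prove that a multi-matrix model with an arbitrary polynomial potential and
bounded norms contains an independent GUE or GOE summand whose variance does
not depend on the dimension, up to a vanishing error in total variation.
Neither convexity nor weak coupling is assumed. As a consequence, a strongly
convergent model has Airy statistics at every regular edge of its spectrum.
In the Hermitian case we also describe the possible limit laws of the largest
eigenvalues with no convergence or regularity assumption.
\end{abstract}

\section{Introduction}

Let $\mathcal H$ be the space of $n\times n$ real symmetric ($\beta=1$) or
complex Hermitian ($\beta=2$) matrices. A {\it matrix model} is a random tuple
$\bM=(M_1,\dots,M_k)\in\mathcal H^k$ with the density
\begin{equation}
\label{model}
Z^{-1}\exp\bigl(-n\Tr P(\bM,\bD)\bigr).
\end{equation}
Here $\bD$ is a finite, possibly empty, family of deterministic matrices in
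$\mathcal H$ (external sources). The potential $P$ is a self-adjoint polynomial
in noncommuting variables, with real coefficients if $\beta=1$. We assume that
its degree is at most $d$ and that the absolute values of its coefficients sum
to at most $\Lambda$. The norm $\|\cdot\|$ of a tuple is the largest operator
norm of its entries, and $\tr=n^{-1}\Tr$. We fix $R\ge1$ with $\|\bD\|\le R$,
and we say that the model has {\it bounded norms} if
\begin{equation}
\label{bounded}
\Pr(\|\bM\|>R)\to0,\qquad n\to\infty .
\end{equation}
Throughout, $n$ may be restricted to a subsequence. Guionnet and Maurel-Segala
\cite{GM2} proved (\ref{bounded}), with a suitable $R$, for a wide class of
Hermitian models. The class contains $\sum_jM_j^{2m}$ plus arbitrary terms of
lower degree, to which one may add $-g\sum[M_i,M_j]^2$ with any $g\ge0$.

For a few potentials the eigenvalues of $M_1$ form a biorthogonal ensemble,
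that is, their joint density is proportional to
\begin{equation}
\label{biorth}
\det(\phi_j(x_i))_{i,j=1}^n\,\det(\psi_j(x_i))_{i,j=1}^n .
\end{equation}
This is so for $\beta=2$ if there is one matrix, or two matrices coupled by
$M_1M_2$. Borodin and Soshnikov \cite{BS} found the Janossy densities of all
ensembles (\ref{biorth}), and with them the laws of the extreme particles. The
large $n$ limits of these laws are expected to be universal. At an edge where
the density of eigenvalues vanishes like a square root, one should see the
Airy$_\beta$ process $\mathfrak a_1>\mathfrak a_2>\dots$\,. This is the limit of
$n^{2/3}(\lambda_i-2)$ for the largest eigenvalues of a matrix $G\in\mathcal H$
with the density $const\cdot\exp(-\frac{\beta n}4\Tr G^2)$, and $\mathfrak a_1$
has the Tracy--Widom law \cite{TW}.

For one matrix this has been proved in great generality, see \cite{DKMVZ},
\cite{BEY}. Special two-matrix models can be treated by Riemann--Hilbert
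methods, see \cite{DK}. A general model (\ref{model}) has no formula of the type
(\ref{biorth}). Figalli and Guionnet \cite{FG} proved universality when $P$ is a
small perturbation of a sum of uniformly convex one-matrix potentials, by
constructing approximate transport maps; see also \cite{JNP}. They also recall
the belief, coming from physics, that universality persists as long as no phase
transition occurs.

Our main result is a structural property of (\ref{model}) that holds at every
coupling. We write $\bG$ for a $k$-tuple of independent copies of $G$.

\begin{theorem}
There are $t>0$ and $C$, depending only on $k,d,\Lambda,R$, with the following
property. For every $n$ and every model (\ref{model}) there is a random tuple
$\bA$, independent of $\bG$ and satisfying $\|\bA\|\le R+1$, such that
$$
d_{TV}\bigl(\bM,\ \bA+\sqrt t\,\bG\bigr)\le\Pr(\|\bM\|>R)+Ce^{-n}.
$$
\end{theorem}

The point is that $t$ does not tend to zero. If $\beta=2$ and $A_1$ is given,
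with eigenvalues $a_j$, then the eigenvalues of $A_1+\sqrt t\,G$ have the density
(\ref{biorth}) with $\phi_j=x^{j-1}$ and $\psi_j=e^{-n(x-a_j)^2/2t}$, see
\cite{BH}, \cite{Jo}. So every Hermitian model with bounded norms is
asymptotically a mixture of the ensembles of \cite{BS}. The Gaussian summand is
already visible on the global scale. Let $\sigma_t$ be the semicircle law of
variance $t$, and let $\boxplus$ denote free convolution.

\begin{corollary}
In a model with bounded norms, every limit in distribution of the empirical
spectral measure of $M_j$ is almost surely of the form $\nu\boxplus\sigma_t$. In
particular, it has a density which is H\"older continuous with exponent $1/3$
and real analytic wherever it is positive.
\end{corollary}

Now we turn to the edges. A point $E$ is a {\it regular right edge} of a measure
$\mu$ if in a neighborhood of $E$ the measure has the density
\begin{equation}
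\label{regular}
\frac1\pi\,g(x)\sqrt{(E-x)_+}\,,\qquad
g\ \text{real analytic},\quad g(E)=\gamma^{3/2}>0 .
\end{equation}
Left edges are reduced to right ones by a change of sign. A family of matrices
{\it converges strongly} if there is a family $\mathbf x$ in a $C^*$-algebra with
a faithful trace $\tau$ such that $\tr Q\to\tau(Q(\mathbf x))$ and
$\|Q\|\to\|Q(\mathbf x)\|$ in probability for every polynomial $Q$ in the
matrices. This is a macroscopic condition: moments converge and there are no
outliers. No rate is required.

\begin{theorem}
Fix $P$ and assume that $(\bM,\bD)$ converges strongly. Let $E$ be a regular
right edge, extreme or internal, of the limiting spectral measure of $M_1$. For a
small fixed $\delta>0$ let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of
$M_1$ below $E+\delta$.

(a) On an extension of the probability space there are random variables
$E_n\to E$ such that, in the sense of finite-dimensional distributions,
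$$
\bigl(\gamma n^{2/3}(\lambda_i-E_n)\bigr)_{i\ge1}\Longrightarrow
(\mathfrak a_i)_{i\ge1}.
$$
In particular, the gaps $\gamma n^{2/3}(\lambda_i-\lambda_{i+1})$ converge
jointly to those of the Airy$_\beta$ process. If one regular edge is chosen for
each of several matrices $M_j$, the limiting processes are independent.

(b) If $\operatorname{Var}\Tr(M_1-z)^{-1}=O(n^{2/3-\alpha})$ for some
$\alpha>0$, locally uniformly in the upper half-plane $\C_+$, then $E_n$ can be
taken deterministic.
\end{theorem}

Assumptions on the spectrum of $M_1$ alone would not suffice. Take $\beta=2$ and
$P=M^2/2-(MD+DM)/2$, where $D$ is a rank one projection. Then $M=D+G$ obeys the
semicircle law and has no outliers, but its largest eigenvalue is not
asymptotically Tracy--Widom \cite{Pe}.

The proof of Theorem 2 is stable under small changes of the potential. This
yields nonconvex, multi-cut examples for which no convergence has to be assumed.
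Let $V$ be a real polynomial of positive even degree with positive leading
coefficient, and let $\mu_V$ be the equilibrium measure of the one-matrix model
with $P=V$. Suppose that $V(x)-\beta\int\log|x-y|\,\mu_V(dy)$ attains its minimum
only on $\supp\mu_V$.

\begin{corollary}
Let $E$ be a regular right edge of $\mu_V$, and fix $R$ and a self-adjoint
polynomial $Q$. There is $\varepsilon_0>0$ such that for
$|\varepsilon|\le\varepsilon_0$ and any $W$, if the model with
$$
P=V(M_1)+W(M_2,\dots,M_k)+\varepsilon\,Q(M_1,\dots,M_k)
$$
satisfies (\ref{bounded}), then
$(\gamma_nn^{2/3}(\lambda_i-E_n))_{i\ge1}\Rightarrow(\mathfrak a_i)_{i\ge1}$ for
some random $E_n$, $\gamma_n$ close to $E$, $\gamma$.
\end{corollary}

For $\beta=2$ we can describe the largest eigenvalues of every model with bounded
norms, including critical models and models with outliers. Let $\mathcal P$ be
the set of sequences $\bp=(p_1\ge p_2\ge\dots\ge0)$ with $\sum p_j^3\le1$. It is
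compact for coordinatewise convergence. Put
\begin{gather}
\Phi_\bp(u)=e^{u^3/3}\prod_{j\ge1}(1+p_ju)\,
e^{-p_ju+p_j^2u^2/2-p_j^3u^3/3},\nonumber\\
\label{kernel}
K_\bp(x,y)=\frac1{(2\pi i)^2}\int_{\Gamma_+}du\int_{\Gamma_-}dv\
\frac{\Phi_\bp(u)}{\Phi_\bp(v)}\,\frac{e^{-ux+vy}}{u-v}\,.
\end{gather}
The contour $\Gamma_-$ consists of the rays $\arg v=\pm4\pi/5$. The contour
$\Gamma_+$ consists of the rays $\arg u=\pm\pi/3$, $|u|\ge1$, joined by a
vertical segment. Both are oriented upwards. For $\bp=0$ this is the Airy kernel.
Deformations of this kind were introduced in \cite{BBP}, \cite{Pe} and, with
infinitely many parameters, in \cite{BP}. We will check that $K_\bp$ defines a
determinantal process $\Pi_\bp$ which almost surely has a largest particle.

\begin{theorem}
Let $\beta=2$ and assume only (\ref{bounded}). Let
$\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $M_1$. On an extension of
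the probability space there are random $E_n\in\mathbb R$ and
$\ell_n\in[\sqrt t\,n^{-2/3},\sqrt t\,n^{-1/2}]$ with the following property.
Every subsequence has a further subsequence along which the point process
$\{(\lambda_i-E_n)/\ell_n\}$ converges to a mixture of the processes $\Pi_\bp$,
in total variation on every half-line $(x_0,+\infty)$. Moreover, $\lambda_1$
fluctuates at least on the Tracy--Widom scale:
\begin{equation}
\label{anti}
\lim_{\varepsilon\to0}\,\limsup_{n\to\infty}\,\sup_{x\in\mathbb R}\,
\Pr\bigl(|\lambda_1-x|\le\varepsilon n^{-2/3}\bigr)=0 .
\end{equation}
\end{theorem}

The idea of producing a Gaussian summand by reversing the heat flow is due to
Erd\H{o}s, P\'ech\'e, Ram\'\i rez, Schlein and Yau \cite{EPRSY}. They applied it
to Wigner matrices, for a time that is a negative power of $n$. We expand the
logarithm of the density instead of the density itself. The logarithm obeys
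Polchinski's equation \cite{Po}, which was used in the forward direction for
convex matrix models in \cite{Je}. Its Taylor coefficients are sums over maps, as
in \cite{BIPZ}, \cite{GM1}. We observe that they grow only geometrically up to
order $n$, so that the time takes over the role of the small coupling constant.
This is carried out in Section 2. Regular edges are treated in Section 3, and
Theorem 3 is proved in Section 4. Section 5 collects some remarks.

\section{Backward heat flow}

Constants in this section depend only on $k,d,\Lambda,R$. We equip
$\mathcal H^k$ with the scalar product $\sum_j\Tr X_jY_j$ and write $|\cdot|$,
$\nabla$, $\Delta$ for the corresponding norm, gradient and Laplacian. Let
$\bB_s$ be the Brownian motion with the generator
$\mathcal L=(\beta n)^{-1}\Delta$, so that $\bB_s$ has the law of $\sqrt s\,\bG$.
We need the standard bound $\Pr(\|G\|>x)\le e^{-cnx^2}$ for $x\ge C_0$.
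Integration and L\'evy's inequality give
\begin{equation}
\label{gauss}
\Ex\tr G^{2h}\le C^h\quad(0\le h\le n),\qquad
\Pr\Bigl(\sup_{r\le s}\|\bB_r\|>x\sqrt s\Bigr)\le2ke^{-cnx^2}\quad(x\ge C_0).
\end{equation}

Put $S(\bX)=-n\Tr P(\bX,\bD)$, where $P=\sum_wc_ww$; we may discard the constant
term. Define real polynomials $U_q$ on $\mathcal H^k$ by the formal identity
$$
\sum_{q\ge0}s^qU_q(\bX)=\sum_{v\ge1}\frac1{v!}\,
\kappa_v\bigl(S(\bX+\sqrt s\,\bG)\bigr),
$$
where $\kappa_v$ is the $v$th cumulant. By Wick's formula, recalled below, this
cumulant is a polynomial in $s$ divisible by $s^{v-1}$. Hence each $U_q$ is a
finite sum, and $U_0=S$. As a formal series in $y$, the function
$\Ex\exp(yS(\bX+\sqrt s\,\bG))$ solves the heat equation. Passing to the
logarithm, comparing the coefficients of $s^q$ and setting $y=1$, we obtain
\begin{equation}
\label{recursion}
(q+1)U_{q+1}=\mathcal LU_q+\frac1{\beta n}\sum_{a+b=q}\nabla U_a\cdot\nabla U_b .
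\end{equation}
Let $\mathcal B$ be the ball $\|\bX\|\le R+1$.

\begin{lemma}
There is $C_1\ge1$ such that for $0\le q\le n$ and $\bX,\bX'\in\mathcal B$,
$$
|U_q(\bX)|\le n^2C_1^{q+1},\qquad\|\nabla U_q(\bX)\|\le nC_1^{q+1},
$$
$$
\|\nabla U_q(\bX)-\nabla U_q(\bX')\|\le nC_1^{q+1}\|\bX-\bX'\| .
$$
\end{lemma}

\begin{proof}
We have
$\Ex\,G_{ab}G_{cd}=n^{-1}(\delta_{ad}\delta_{bc}+(2-\beta)\delta_{ac}\delta_{bd})$.
So Wick's formula writes $U_q$ as a sum over the following diagrams $\Gamma$.
Take $v$ labelled discs and write words $w_1,\dots,w_v$ on their boundaries. Join
$q$ disjoint pairs of letters by ribbons, both letters of a pair being the same
$X_j$. If $\beta=1$, each ribbon may be twisted or not. Since we are computing
cumulants, the resulting surface must be connected, and therefore $v\le q+1$.

Each disc contributes a factor $-nc_{w_i}$ and each ribbon a factor $n^{-1}$.
Each of the $f$ boundary components contributes the trace of the product of the
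unpaired letters met along it. Thus
\begin{equation}
\label{diagrams}
U_q=n^2\sum_\Gamma a_\Gamma T_\Gamma,\qquad
a_\Gamma=\frac{(-1)^v}{v!}\,c_{w_1}\cdots c_{w_v}\,n^{v-q+f-2}.
\end{equation}
Here $T_\Gamma$ is a product of normalized traces of words in $\bX,\bD$, with at
most $d(q+1)$ letters altogether. The exponent of $n$ in $a_\Gamma$ is
nonpositive by Euler's formula.

We claim that $\sum_\Gamma|a_\Gamma|\le C^{q+1}$. Fix $v$ and the words. For an
upper bound we may allow any two letters to be paired. Every diagram contains a
spanning tree of $v-1$ ribbons. By Cayley's formula there are at most
$v^{v-2}(2d^2)^{v-1}$ choices for the tree together with its points of attachment
and its twists. The tree glues the discs into a single disc, which has at most
$dv$ letters on its boundary. The other $h=q-v+1$ ribbons occupy $2h$ of these
letters, and this set can be chosen in at most $2^{dv}$ ways.

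It remains to sum $n^{v-q+f-2}=n^{f-h-1}$ over all ways of attaching $h$ ribbons
to $2h$ given points on the boundary of one disc. By Wick's formula again, this
sum is exactly $\Ex\tr G^{2h}$. Since $h\le n$, (\ref{gauss}) gives
$$
\sum_\Gamma|a_\Gamma|\le\sum_{v=1}^{q+1}\frac{v^{v-2}}{v!}\,\Lambda^v(2d^2)^{v-1}
2^{dv}C^{q-v+1}.
$$
The claim follows because $v^v\le e^vv!$.

Finally, suppose that $T_\Gamma$ has $m$ letters. On $\mathcal B$ we have
$|T_\Gamma|\le(R+1)^m$. Each component of
$n\nabla\operatorname{Re}(a_\Gamma T_\Gamma)$ is the self-adjoint part of a sum
of at most $m$ terms. Each term is $a_\Gamma$ times a word times a product of
normalized traces, with $m-1$ letters altogether. Hence the operator norm of this
component, and its Lipschitz constant in the operator norm, are at most
$|a_\Gamma|m^2(R+1)^m$. Summation over $\Gamma$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem 1]
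Let $t\le e^{-2}/C_1$. For $0\le s\le t$ put
$$
U(s,\bX)=\sum_{q=0}^{n-1}(-s)^qU_q(\bX),\qquad
\mathcal E=\partial_sU+\mathcal LU+\frac1{\beta n}|\nabla U|^2 .
$$
By (\ref{recursion}), the terms of order less than $n-1$ in $s$ cancel, and
$$
\mathcal E=n(-s)^{n-1}U_n+\frac1{\beta n}
\sum_{\substack{a,b\le n-1\\a+b\ge n}}(-s)^{a+b}\,\nabla U_a\cdot\nabla U_b .
$$
Since $|\nabla U_a\cdot\nabla U_b|\le kn\|\nabla U_a\|\|\nabla U_b\|$, Lemma 1
yields
\begin{equation}
\label{defect}
|\mathcal E|\le Cn^4(C_1t)^{n-1}\le C'e^{-n}\qquad
\text{on }[0,t]\times\mathcal B .
\end{equation}
The same lemma shows that on $[0,t]\times\mathcal B$ the vector field
$b_s=\frac2{\beta n}\nabla U(s,\cdot)$ is bounded by a constant $L$ and is
$L$-Lipschitz in $s$ and $\bX$, all in the operator norm. Extend $b_s$ to
$\mathcal H^k$ by composing it with the radial retraction onto $\mathcal B$.
Using (\ref{gauss}), decrease $t$ so that $Lt\le1/8$ and
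$\Pr(\sup_{s\le t}\|\bB_s\|>1/8)\le2ke^{-n}$. This fixes $t$.

Let $\mathbb P$ be the law of the solution of
\begin{equation}
\label{sde}
d\bX_s=d\bB_s+b_s(\bX_s)\,ds,\qquad0\le s\le t,
\end{equation}
where $\bX_0=\bM$ is independent of $\bB$. Consider the event
$$
\Omega=\Bigl\{\|\bX_t\|\le R+\tfrac12,\quad
\sup_{s\le t}\|\bX_s-\bX_t\|\le\tfrac12\Bigr\}.
$$
Paths in $\Omega$ stay in $\mathcal B$. If $\sup\|\bB_s\|\le1/8$, then
$\sup\|\bX_s-\bX_0\|\le1/4$. Therefore
\begin{equation}
\label{Pbad}
\mathbb P(\Omega^c)\le\Pr(\|\bM\|>R)+2ke^{-n}.
\end{equation}

Let $\mathbb W$ be the $\sigma$-finite law of our Brownian motion started from
the Lebesgue measure. The theorem of Girsanov and It\^o's formula show that on
$\Omega$
\begin{align*}
\frac{d\mathbb P}{d\mathbb W}
&=Z^{-1}e^{S(\bX_0)}\exp\Bigl(\int_0^t\nabla U\cdot d\bX_s
-\frac1{\beta n}\int_0^t|\nabla U|^2ds\Bigr)\\
&=Z^{-1}\exp\Bigl(U(t,\bX_t)-\int_0^t\mathcal E(s,\bX_s)\,ds\Bigr).
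\end{align*}
Up to the error (\ref{defect}), this depends only on the endpoint of the path.
Accordingly, we introduce the finite measure
$$
d\mathbb Q=Z^{-1}e^{U(t,\bX_t)}\,\mathbf 1\{\|\bX_t\|\le R+\tfrac12\}\,d\mathbb W
$$
and its normalization $\overline{\mathbb Q}$. The measure $\mathbb W$ is
invariant under time reversal. Hence, under $\overline{\mathbb Q}$, the process
$\bX_{t-s}-\bX_t$ is a Brownian motion independent of $\bX_t$. It follows that
$\overline{\mathbb Q}(\Omega^c)\le2ke^{-n}$, and that $\bX_0=\bA+\sqrt t\,\bG$
with $\bA=\bX_t$ independent of $\bG$.

On $\Omega$ we have $d\mathbb P=(1+O(e^{-n}))\,d\mathbb Q$. In particular, the
mass of $\mathbb Q$ is bounded, and $\mathbb Q(\Omega^c)=O(e^{-n})$. (Finitely
many values of $n$ can be absorbed in the constant $C$ of the theorem.) Together
with (\ref{Pbad}), this bounds the total mass of $|\mathbb P-\mathbb Q|$ by
$\Pr(\|\bM\|>R)+Ce^{-n}$. The mass of $|\mathbb Q-\overline{\mathbb Q}|$ obeys
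the same bound. Thus
\begin{equation}
\label{pathTV}
d_{TV}(\mathbb P,\overline{\mathbb Q})\le\Pr(\|\bM\|>R)+Ce^{-n},
\end{equation}
and the theorem follows by taking the law of $\bX_0$.
\end{proof}

Let $\mu_A$ denote the empirical spectral measure of a matrix $A$. By Pastur's
theorem \cite{Pa}, $\mu_A\to\nu$ implies
$\mu_{A+\sqrt tG}\to\nu\boxplus\sigma_t$. Passing to a subsequence along which
$\mu_{A_j}$ converges in distribution, we get the first assertion of Corollary 1.
The second one is Biane's regularity theorem for $\nu\boxplus\sigma_t$ \cite{Bi}.

\section{Regular edges}

An eigenvalue of $A$ outside the support of its limiting measure can change the
edge statistics of $A+\sqrt t\,G$. We first exclude such eigenvalues, using the
description of $\bA$ provided by (\ref{sde}) and (\ref{pathTV}).

For a matrix $A$ and a compactly supported probability measure $\nu$, let
$\dist(A,\nu)$ be the larger of two numbers: the L\'evy distance between $\mu_A$
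and $\nu$, and the Hausdorff distance between the spectrum of $A$ and $\supp\nu$.
By Weyl's inequality it is $1$-Lipschitz in $A$ for the operator norm. A
{\it trace polynomial} is a polynomial in some matrices and in normalized traces
of words in them.

\begin{lemma}
Fix $P$, and let $\bX_s$ solve (\ref{sde}) with an arbitrary initial condition
$\bX_0$ independent of $\bB$.

(a) For every $\eta>0$ there is a tuple $\bY$ of self-adjoint trace polynomials,
not depending on $n$, such that $\Pr(\|\bX_t-\bY\|\le\eta)\to1$ uniformly over
$\|\bX_0\|\le R$. Its arguments are $\bX_0$, the sources that occur in $P$, and
finitely many increments of $\bB$. The same $\bY$ serves for all potentials of
our class whose coefficients are close enough to those of $P$.

(b) If $(\bX_0,\bD)$ converges strongly and $\Pr(\|\bX_0\|>R)\to0$, then there
are measures $\nu_j$, depending only on the strong limit, such that
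$\dist((\bX_t)_j,\nu_j)\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\theta>0$ be small. Truncate the series for $b_s$ at a fixed order, and
replace each $a_\Gamma$ in (\ref{diagrams}) by its limit as $n\to\infty$. This
produces a tuple of trace polynomials $\widehat b_s$ that does not depend on $n$.
By Lemma 1 the order can be chosen so that $\|b_s-\widehat b_s\|\le\theta$ on
$[0,t]\times\mathcal B$ for large $n$, both for $P$ and for all nearby
potentials.

Take $h=t/l$, $\bY_0=\bX_0$ and
$$
\bY_{i+1}=\bY_i+h\,\widehat b_{ih}(\bY_i)+\bB_{(i+1)h}-\bB_{ih},\qquad0\le i<l .
$$
With probability tending to one, $\sup\|\bX_s\|\le R+1/4$ and $\bB$ oscillates by
at most $C\sqrt h$ on each step. In that case the errors
$e_i=\|\bY_i-\bX_{ih}\|$ satisfy
$$
e_{i+1}\le(1+Lh)e_i+Ch(\theta+\sqrt h)
$$
as long as $\bY_i\in\mathcal B$. For small $\theta$ and $h$, induction shows that
$\bY_i\in\mathcal B$ and $e_i\le C(\theta+\sqrt h)$ for all $i$. This proves (a)
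with $\bY=\bY_l$.

A strongly convergent family remains strongly convergent when independent GUE
matrices \cite{Ma} or GOE matrices \cite{FSW} are added to it. So in case (b)
every component $Y_j$ converges strongly, which means that
$\dist(Y_j,\nu_j^\eta)\to0$ for some measure $\nu_j^\eta$. By Weyl's inequality
the quantile functions of $\nu_j^\eta$ and $\nu_j^{\eta'}$ differ by at most
$\eta+\eta'$. Hence they converge uniformly as $\eta\to0$, and the limit defines
$\nu_j$.
\end{proof}

For a probability measure $\nu$ put
$$
m_\nu(z)=\int\frac{\nu(dx)}{x-z}\,,\qquad H_\nu(w)=w-t\,m_\nu(w).
$$
For $z\in\C_+$ the equation $H_\nu(w)=z$ has exactly one solution in $\C_+$,
namely $\omega_\nu(z)=z+t\,m_{\nu\boxplus\sigma_t}(z)$, see \cite{Bi}.

We will use the results of Alt, Erd\H{o}s, Kr\"uger and Schr\"oder
\cite[Section 2]{AEKS} for the matrix $A+\sqrt t\,G$, where $A$ is deterministic
and bounded. We may take $A$ diagonal. The solution of their Dyson equation is
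then diagonal as well, and its entries satisfy
$$
-\frac1{m_j}=z-a_j+\frac tn\sum_im_i+(2-\beta)\frac tn\,m_j .
$$
Let $\nu_A=\mu_A$ if $\beta=2$, and let $\nu_A$ be the ordinary convolution
$\mu_A*\sigma_{t/n}$ if $\beta=1$. Abbreviate $H_A=H_{\nu_A}$ and
$\omega_A=\omega_{\nu_A}$. The equation says that $m_j$ is the Stieltjes
transform of $\delta_{a_j}$, respectively of $\delta_{a_j}*\sigma_{t/n}$, at the
point $\omega_A(z)$. So their self-consistent density $\rho_A$ is the density of
$\nu_A\boxplus\sigma_t$. In this setting their results read as follows.

\smallskip
{\it Suppose that
$\rho_A(x)\sim\pi^{-1}\gamma_A^{3/2}\sqrt{E_A-x}$ as $x\uparrow E_A$, where
$c\le\gamma_A\le C$, and that $\rho_A=0$ on $[E_A,E_A+c]$. Suppose also that
$\omega_A(z)$ stays at distance at least $c$ from $\supp\nu_A$ when
$|\operatorname{Re}z-E_A|\le c$. Let $\lambda_1\ge\lambda_2\ge\dots$ be the
eigenvalues of $A+\sqrt t\,G$ below a point of the gap that is separated from its
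ends. Then
\begin{equation}
\label{airy}
\bigl(\gamma_An^{2/3}(\lambda_i-E_A)\bigr)_{i\ge1}\Longrightarrow
(\mathfrak a_i)_{i\ge1}.
\end{equation}
Furthermore, for every $\epsilon>0$, with probability tending to one,
\begin{equation}
\label{locallaw}
\bigl|\tr(A+\sqrt t\,G-z)^{-1}-m_{\nu_A\boxplus\sigma_t}(z)\bigr|
\le n^{-1+\epsilon}
\end{equation}
on any fixed compact subset of $\C_+$ that lies close enough to $E_A$.}
\smallskip

The next lemma checks these hypotheses.

\begin{lemma}
Let $\nu$ be compactly supported, and let $E$ be a regular right edge of
$\mu=\nu\boxplus\sigma_t$. Then $H_\nu$ is holomorphic in a disc centered at a
real point $\xi\notin\supp\nu$, and
$$
H_\nu(\xi)=E,\qquad H_\nu'(\xi)=0,\qquad H_\nu''(\xi)=2t^{-2}\gamma^{-3}.
$$
There is $\eta>0$ such that (\ref{airy}) and (\ref{locallaw}) hold for every
sequence of matrices with $\dist(A,\nu)\le\eta$. Here $E_A$ is the minimum of
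$H_A$ on a small interval around $\xi$, and $(E_A,\gamma_A)\to(E,\gamma)$ as
$n\to\infty$ and $\dist(A,\nu)\to0$.
\end{lemma}

\begin{proof}
By (\ref{regular}), the imaginary part of $m_\mu(z)-g(z)\sqrt{z-E}$ tends to zero
on a real interval around $E$. By reflection, this function is holomorphic near
$E$ and real on the real axis. Therefore $\omega_\nu$ is a convergent power
series in $\zeta=\sqrt{z-E}$ with real coefficients,
$$
\omega_\nu=\xi+t\gamma^{3/2}\zeta+O(\zeta^2).
$$
Let $\zeta(w)$ be the inverse series; it is univalent in a disc around $\xi$. The
identity $H_\nu(w)=E+\zeta(w)^2$ holds on an open subset of the upper half of
this disc, and hence on the whole upper half. Its right-hand side is real on the
diameter. By the Stieltjes inversion formula, $\nu$ has no mass there. This
proves the first assertion.

Let $\eta$ be small and $n$ large. On a smaller fixed disc, $H_A$ is then
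holomorphic and uniformly close to $H_\nu$. It has a unique critical point
$\xi_A$ near $\xi$, which is real. With $E_A=H_A(\xi_A)$ we can write
$H_A=E_A+\zeta_A^2$, where $\zeta_A$ is uniformly close to $\zeta$, univalent,
and real and increasing on the real axis.

For $z\in\C_+$ in a fixed neighborhood of $E$, the point
$\zeta_A^{-1}(\sqrt{z-E_A})$ belongs to $\C_+$ and solves $H_A(w)=z$. So it
equals $\omega_A(z)$. Consequently, $\omega_A(z)$ stays away from $\supp\nu_A$ in
this neighborhood. The same is true above the neighborhood, because
$\operatorname{Im}\omega_A(z)\ge\operatorname{Im}z$. Finally, on a fixed interval
around $E$,
$$
\rho_A(x)=\frac{\operatorname{Im}\omega_A(x+i0)}{\pi t}
=\frac1\pi\bigl(\gamma_A^{3/2}+O(|x-E_A|)\bigr)\sqrt{(E_A-x)_+}\,,
$$
where $\gamma_A^{3/2}=1/(t\,\zeta_A'(\xi_A))$ is close to $\gamma^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Strong convergence implies (\ref{bounded}) for a suitable $R$. By Theorem 1 there
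is a coupling in which $\bM=\bA+\sqrt t\,\bG$ with probability tending to one. By
(\ref{pathTV}) and Lemma 2(b), $\dist(A_j,\nu_j)\to0$ in probability. The
limiting spectral measure of $M_j$ is therefore $\nu_j\boxplus\sigma_t$. We apply
Lemma 3 conditionally on $\bA$ and take $E_n=E_{A_1}$. Given $\bA$, the matrices
$A_j+\sqrt t\,G_j$ are independent, and their conditional limit laws do not
depend on $\bA$. This proves (a).

For (b) we may assume $\alpha<1/2$. Write $\nu=\nu_1$ and $A=A_1$, and let $A'$
be an independent copy of $A$. Choose $r>0$ so small that $H_\nu$ maps the
segment $\xi+e^{i\pi/4}(0,r]$ into the part of $\C_+$ where (\ref{locallaw})
applies. This is possible since $H_\nu''(\xi)>0$. Let
$J=\xi+e^{i\pi/4}[\varrho,r]$ with $0<\varrho<r$, and let
$\mathcal K\subset\C_+$ be a small compact neighborhood of $H_\nu(J)$.

By Cauchy's formula, the variance bound controls the supremum of
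$|m_{\mu_{M_1}}-\Ex\,m_{\mu_{M_1}}|$ over $\mathcal K$. Combining it with
(\ref{locallaw}), we find that with probability tending to one
$$
\sup_{\mathcal K}|\omega_A-\omega_{A'}|\le n^{-2/3-\alpha/3}.
$$
For $w\in J$ and $z=H_A(w)\in\mathcal K$ this gives
$$
|H_{A'}(w)-H_A(w)|=|H_{A'}(\omega_A(z))-H_{A'}(\omega_{A'}(z))|
\le Cn^{-2/3-\alpha/3}.
$$
The function $H_A-H_{A'}$ is holomorphic and bounded in the disc $|w-\xi|<r$. In
this disc slit along $J$, the harmonic measure of $J$, seen from any point of
$[\xi-\varrho,\xi+\varrho]$, is $1-O(\sqrt{\varrho/r})$ by Beurling's estimate.
If $\varrho$ is small enough, the two-constants theorem now gives
$H_A-H_{A'}=o(n^{-2/3})$ on $[\xi-\varrho,\xi+\varrho]$. Taking minima over this
interval, we see that $n^{2/3}(E_A-E_{A'})\to0$ in probability. Hence $E_A$ can
be replaced by its median.
\end{proof}

\begin{proof}[Proof of Corollary 2]
Enlarge $R$ so that $\supp\mu_V\subset(-R,R)$. We condition on $M_2,\dots,M_k$
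and regard them as sources $\bD$. It is enough to treat the one-matrix model
$V(M)+\varepsilon Q(M,\bD)$ with deterministic sources, $\|\bD\|\le R$, under the
assumption (\ref{bounded}). One value of $t$ serves for all $|\varepsilon|\le1$.

We first show that for every $\eta'>0$ and all small $\varepsilon$,
\begin{equation}
\label{close}
\Pr(\dist(M,\mu_V)\le\eta')\to1 .
\end{equation}
Condition on $\|M\|\le R$. The perturbation changes the density by a factor
$e^{O(\varepsilon n^2)}$. By the large deviation principle
\cite[Section 2.6]{AGZ}, $\mu_M$ lies in any prescribed neighborhood of $\mu_V$
with probability tending to one, provided $\varepsilon$ is small. Next, fix the
eigenvectors and all but one of the unordered eigenvalues. A bounded rank one
change of $M$ changes $\Tr Q$ by $O(1)$. So the remaining eigenvalue has a
density on $[-R,R]$ proportional to
$$
\exp\Bigl(-nV(x)+\beta\sum_j\log|x-x_j|+O(\varepsilon n)\Bigr).
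$$
Let $c_V$ be the minimum of $V(x)-\beta\int\log|x-y|\,\mu_V(dy)$. Suppose that
$\varepsilon$ is small and that the empirical measure of the $x_j$ is close to
$\mu_V$. By upper semicontinuity, the exponent is at most $-n(c_V+2c)$ outside
the $\eta'$-neighborhood of $\supp\mu_V$, for some $c=c(\eta')>0$. The measure
$\mu_V$ has a bounded density and a continuous logarithmic potential, so Jensen's
inequality with respect to $\mu_V$ bounds the normalizing integral below by
$e^{-n(c_V+c)}$. A union bound over the $n$ eigenvalues gives (\ref{close}).

For $\varepsilon=0$ we conclude that $M$ converges strongly, and that
$\mu_V=\nu\boxplus\sigma_t$ with $\nu$ given by Lemma 2(b). Take $\eta$ from
Lemma 3, and take $Y$ from Lemma 2(a) for the potential $V$ and the accuracy
$\eta/4$. Note that $Y$ does not involve $\bD$. For every deterministic sequence
with $\dist(X_0,\mu_V)\to0$ we have $\Pr(\dist(Y,\nu)\le\eta/3)\to1$. Hence there
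is $\eta'>0$ such that this probability is at least $1/2$ whenever $n$ is large
and $\dist(X_0,\mu_V)\le\eta'$.

By Gaussian concentration, the $n^{-1/4}$-neighborhood of a set of Brownian
increments of probability $1/2$ has probability tending to one. Also, $Y$ is
Lipschitz on bounded sets in the operator norm. Thus
$\Pr(\dist(Y,\nu)\le\eta/2)\to1$ uniformly over such $X_0$. For small
$\varepsilon$, (\ref{close}), Lemma 2(a) and (\ref{pathTV}) now give
$\Pr(\dist(A,\nu)\le\eta)\to1$, and Lemma 3 applies.
\end{proof}

\section{Largest eigenvalues without regularity}

Let $\beta=2$, and let $A$ be a deterministic matrix with eigenvalues
$a_1\ge\dots\ge a_n$. The eigenvalues of $A+\sqrt t\,G$ form a determinantal
process with the kernel (\cite{BH}, \cite{Jo})
\begin{equation}
\label{BHJ}
\frac n{(2\pi i)^2\,t}\int dz\oint dw\
\frac{e^{\frac n{2t}((z-x)^2-(w-y)^2)}}{z-w}\prod_{j=1}^n\frac{z-a_j}{w-a_j}\,.
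\end{equation}
Here $w$ goes counterclockwise around the $a_j$, and $z$ goes upwards along a
vertical line to the right of the $w$-contour. Define $\xi>a_1$ by
$\sum_j(\xi-a_j)^{-2}=n/t$, and put
\begin{equation}
\label{parameters}
\begin{gathered}
\kappa=\Bigl(\sum_j(\xi-a_j)^{-3}\Bigr)^{1/3},\qquad
p_j=\frac1{\kappa(\xi-a_j)}\,,\\
E_n=\xi+\frac tn\sum_j\frac1{\xi-a_j}\,,\qquad\ell_n=\frac{t\kappa}n\,.
\end{gathered}
\end{equation}
Comparing the $\ell^3$ and $\ell^2$ norms, we get
$\sqrt t\,n^{-2/3}\le\ell_n\le\sqrt t\,n^{-1/2}$. Complete $(p_j)$ by zeros to a
point $\bp\in\mathcal P$. It belongs to the set $\mathcal P_0$ of finitely
supported sequences with $\sum p_j^3=1$. This set is dense in $\mathcal P$, and
each of its points arises from some $n$, $A$ and $t$: take $a_j=-1/p_j$ and
$n/t=\sum p_j^2$.

For $z=\xi+u/\kappa$ and $x=E_n+\ell_nx'$ we have the exact identity
$$
\frac n{2t}(z-x)^2=\frac n{2t}(\xi-x)^2-ux'-u\sum_jp_j+\frac{u^2}2\sum_jp_j^2 .
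$$
Make the same substitution in $w$ and $y$. The Gaussian factors allow us to move
the contours to $\Gamma_\pm$. Then (\ref{BHJ}), multiplied by $\ell_n$, becomes
$K_\bp(x',y')$ up to a conjugation, which does not affect the correlation
functions. So the rescaled eigenvalues have the kernel (\ref{kernel}) already for
finite $n$, and it remains to study the dependence on $\bp$.

\begin{proposition}
For every $\bp\in\mathcal P$ the kernel $K_\bp$ defines a determinantal process
$\Pi_\bp$, which almost surely has a largest particle. Its restriction to any
half-line $(x_0,+\infty)$ depends continuously on $\bp$ in total variation.
\end{proposition}

\begin{proof}
Since $\sum_{j>J}p_j^4\le J^{-1/3}$, the function $\Phi_\bp(u)$ is continuous on
$\mathcal P\times\C$. Put $\varphi(u)=\log|(1+u)e^{-u+u^2/2}|$. Then
$$
\log|\Phi_\bp(u)|=\Bigl(1-\sum_jp_j^3\Bigr)\frac{\operatorname{Re}u^3}3
+\sum_j\varphi(p_ju),\qquad
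\frac{\partial}{\partial r}\varphi(re^{i\theta})
=\frac{r^2(\cos3\theta+r\cos2\theta)}{|1+re^{i\theta}|^2}\,.
$$
Both cosines are negative for $\theta=\pm\pi/3$, and both are positive for
$\theta=\pm4\pi/5$. On these rays $\varphi$ has the corresponding sign, and
$|\varphi|\ge c\min(r^2,r^3)$. For $p\le1\le r$ we have
$\min(p^2r^2,p^3r^3)\ge p^3r^2$. Therefore, uniformly in $\bp$,
$$
|\Phi_\bp(u)|\le Ce^{-c|u|^2}\ \text{ on }\Gamma_+,\qquad
|\Phi_\bp(v)|^{-1}\le Ce^{-c|v|^2}\ \text{ on }\Gamma_- .
$$
Moreover, $\operatorname{Re}u\ge1/2$ on $\Gamma_+$ and $\operatorname{Re}v\le0$
on $\Gamma_-$. It follows that $K_\bp(x,y)$ is continuous in $(\bp,x,y)$, and
that $|K_\bp(x,y)|\le C(x_0)e^{-x/2}$ for $x,y\ge x_0$.

For $\bp\in\mathcal P_0$ the Janossy densities on $I=(x_0,+\infty)$ are
$$
\mathcal J_{m,I}(x_1,\dots,x_m)=\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{I^l}
\det\bigl(K_\bp(x_i,x_j)\bigr)_{i,j=1}^{m+l}\,dx_{m+1}\cdots dx_{m+l}.
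$$
By Hadamard's inequality and dominated convergence, the right-hand side is
continuous on all of $\mathcal P$ in the norm
$\sum_m\|\mathcal J_{m,I}\|_{L^1}/m!$. Positivity, normalization and consistency
in $I$ pass to the limit, and so do the correlation functions. This proves the
existence and the continuity of $\Pi_\bp$. It also shows that there are finitely
many particles in $I$.

We still have to prove that $\Pi_\bp$ is almost surely nonempty. Let $F_\bp(x)$
be the probability that $(x,+\infty)$ contains no particle. For
$\bp\in\mathcal P_0$ this is the distribution function of a convex function of a
Gaussian vector, so it is log-concave by Pr\'ekopa's theorem. By continuity,
$F_\bp$ is log-concave for all $\bp$. It is also nondecreasing, and
$F_\bp(+\infty)=1$. Hence $F_\bp(-\infty)=0$ unless $F_\bp\equiv1$.

In the latter case $K_\bp(x,x)\equiv0$. Differentiating (\ref{kernel}), we find
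that one of the entire functions
$$
\int_{\Gamma_+}\Phi_\bp(u)e^{-ux}\,du,\qquad
\int_{\Gamma_-}\Phi_\bp(v)^{-1}e^{vx}\,dv
$$
vanishes identically. Suppose it is the first one. Taking the Laplace transform
in $x>0$, we see that the Cauchy integral of $\Phi_\bp$ over $\Gamma_+$ vanishes
to the left of $\Gamma_+$. By the jump relation it equals $\pm\Phi_\bp$ to the
right, so $\Phi_\bp(u)\to0$ as $u\to+\infty$. This is impossible, because
$\Phi_\bp\ge1$ on the positive axis. If it is the second one, the same argument
shows that $1/\Phi_\bp$ is holomorphic to the left of $\Gamma_-$ and tends to
zero along the negative axis. But $1/\Phi_\bp$ either has a pole at $-1/p_1$ or
equals $e^{-v^3/3}$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
By Theorem 1 we may replace $M_1$ by $A_1+\sqrt t\,G$. Define $E_n$, $\ell_n$ and
$\bp_n$ from $A_1$ by (\ref{parameters}). Given $A_1$, the rescaled eigenvalues
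have the law $\Pi_{\bp_n}$. Since $\mathcal P$ is compact, $\bp_n$ converges in
distribution along a further subsequence, and Proposition 1 gives the convergence
of the mixtures.

By Proposition 1 and Dini's theorem, $F_\bp(x)$ is continuous on the compact
space $\mathcal P\times[-\infty,+\infty]$. So the functions $F_\bp$ are uniformly
equicontinuous. Together with $\ell_n\ge\sqrt t\,n^{-2/3}$, this gives
(\ref{anti}).
\end{proof}

\section{Concluding remarks}

An error term is unavoidable in Theorem 1, and it cannot decay faster than
exponentially in $n$. For $P=M^4$ and large $x$ we have
$\Pr(\|M\|>x)\le e^{-cnx^4}$. On the other hand, for every $A$,
$$
\Pr(\|A+\sqrt t\,G\|>x)\ge\Pr(\sqrt t\,G_{11}>x)\ge e^{-Cnx^2/t}.
$$
Choosing $x$ large, we see that the total variation distance is at least
$e^{-C(t)n}$.

The proof of Theorem 1 uses the formula (\ref{model}) only on the ball
$\|\bM\|\le R+1$. It therefore covers potentials that are not bounded below, if
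the measure is cut off outside this ball. The theorem is also not tied to the
edges. Any statement that holds for $\bA+\sqrt t\,\bG$ with deterministic $\bA$,
such as the bulk results of \cite{LSY}, can be applied conditionally on $\bA$.

We have not shown that a given model converges as $n\to\infty$. For general
potentials even the convergence of the free energy is listed as an open problem
in \cite{GM2}. Theorem 2 reduces the universality of the edge statistics, up to
a shift, to macroscopic questions of this kind. Theorem 3 describes what can
happen at the top of the spectrum when its hypotheses fail.

\end{document}
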